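\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{MainTheorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Sn}{\mathrm{S}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\rk}{\mathop{\mathrm{rk}}}

\begin{document}
\title{Subgroups of finite groups: enumeration by abelian sections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite group $G$ has an abelian section $A$ such that $G$ has at most $|G|^{O(\sqrt{\log|G|})}$ times as many subgroups as $A$. Pyber's conjecture on the subgroups of $\Sn_n$, proved by Roney-Dougal and Tracey, is one instance of this general law. As new applications, we show that $\GL_n(p)$ has $p^{n^4/64+O(n^3)}$ subgroups, with a corresponding result for all finite simple classical groups, and that $\SL_d(\F_p[[t]])$ has $n^{(1/8+o(1))\log_pn}$ open subgroups of index at most $n$ when $p\nmid d$. The constant $1/8$ in Shalev's gap theorem is therefore best possible, which answers a question of Mann.

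\smallskip
\noindent MSC areas: 20D60, 20E07, 20F05, 20G40, 20E18, 05A16.
\end{abstract}

\section{Introduction}

This paper shows that the number of subgroups of an arbitrary finite group is determined, up to a small error, by its abelian sections. We apply this to the finite classical groups and to subgroup growth.

A \emph{section} of a finite group $G$ is a quotient $A/B$, where $B\unlhd A\le G$. Its subgroups correspond to the subgroups lying between $B$ and $A$. So the size of the set $\Sub(G)$ of subgroups of $G$ is at least
\[\sa(G):=\max\{|\Sub(A/B)| : A/B\text{ an abelian section of }G\}.\]
This lower bound is convenient, because subgroups of abelian groups are easy to count.

Matching upper bounds are much harder, and have been found for one family of groups at a time. Borovik, Pyber and Shalev \cite{BPS} proved that $|\Sub(G)|\le|G|^{(1/4+o(1))\log|G|}$, where $\log$ means $\log_2$, and Fusari and Spiga \cite{FS} sharpened this. The bound is attained by elementary abelian $2$-groups, but it takes no account of the structure of $G$. In the work of Goldfeld, Lubotzky, Nikolov and Pyber \cite{GLP,LN} on arithmetic groups, the main term comes from abelian sections of Borel subgroups. For $\Sn_n$, Pyber \cite{Pyber} conjectured in 1993 that the lower bound coming from $C_2^{\lfloor n/2\rfloor}$ is essentially the truth. Roney-Dougal and Tracey \cite{RDT} confirmed this, showing that
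\begin{equation}\label{eq:RDT}
|\Sub(\Sn_n)|\le 2^{n^2/16+O(n^{3/2})}.
\end{equation}
Their proof rests on a close study of subdirect products, and on computations with transitive $2$-groups of degree up to $32$.

Our main theorem says that the same phenomenon occurs in every finite group.

\begin{MainTheorem}\label{thm:main}
There is an absolute constant $\gamma$ such that every finite group $G$ satisfies
\[\sa(G)\le|\Sub(G)|\le|G|^{\gamma\sqrt{\log|G|}}\,\sa(G).\]
If $G$ is a $p$-group then $\log|G|$ may be replaced by $\log_p|G|$.
\end{MainTheorem}

Thus $\log|\Sub(G)|$, which can be as large as $\frac14(\log|G|)^2$, is always within $O((\log|G|)^{3/2})$ of $\log\sa(G)$. The same is true if we count conjugacy classes of subgroups. In Section~\ref{sec:main} we recover \eqref{eq:RDT} from Theorem~\ref{thm:main} in a few lines, with the same error term and without a computer.

A first consequence is that, in the Borovik--Pyber--Shalev bound, the order of $G$ can be replaced by that of its largest abelian section.

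\begin{MainTheorem}\label{thm:BPS}
If every abelian section of a finite group $G$ has order at most $2^a$, where $a\ge2$, then
\[|\Sub(G)|\le 2^{a^2/4+O((a\log a)^{3/2})}.\]
\end{MainTheorem}

Next we prove the analogue of Pyber's conjecture for the classical groups. For comparison, applying the general bound for $p$-groups to a Sylow subgroup gives $1/16$ where we obtain $1/64$.

\begin{MainTheorem}\label{thm:classical}
Let $n\ge2$ and $q=p^f$, with $p$ prime. The following hold, with absolute implied constants.
\begin{enumerate}[\upshape(i)]
\item $\log_p|\Sub(\GL_n(q))|=\frac14f^2\lfloor n^2/4\rfloor^2+O(f^{3/2}n^3)$.
\item If $G$ is a finite simple classical group of dimension $n$ and characteristic $p$, then
\[|\Sub(G)|=|G|^{(1/64+O(1/n))\log_p|G|}.\]
\end{enumerate}
\end{MainTheorem}

Our methods also apply to infinite groups. Let $s_n(\Gamma)$ be the number of open subgroups of index at most $n$ in a profinite group $\Gamma$. Shalev \cite{Shalev} proved that if $\Gamma$ is a pro-$p$ group and $s_n(\Gamma)\le n^{c\log_pn}$ for some $c<1/8$ and all large $n$, then $\Gamma$ is $p$-adic analytic, so that $s_n(\Gamma)$ is polynomially bounded. Mann asked how far $1/8$ can be increased (see \cite{Mann,BG}). Barnea and Guralnick \cite{BG} used $\SL_2(\F_p[[t]])$ to show that for odd $p$ the answer is at most $1/2$, and we know of no better published bound.

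\begin{MainTheorem}\label{thm:growth}
Let $q$ be a power of a prime $p$, let $d\ge2$ be coprime to $p$, and let $\Gamma$ be an open subgroup of $\SL_d(\F_q[[t]])$. Then as $n\to\infty$,
\[\log_ps_n(\Gamma)=\tfrac18(\log_pn)^2+O_\Gamma((\log n)^{3/2}).\]
In particular, the constant $1/8$ in Shalev's theorem is best possible for every prime $p$.
\end{MainTheorem}

\medskip

Behind these results is an approximate description of all of the subgroups of a finite group. To treat $p$-groups and general groups together, we make a definition. For a prime $b$ and a positive integer $k$, we call $G$ \emph{$(b,k)$-small} if $|G|\le b^{k^2}$ and either $b=2$ or $G$ is a $b$-group. Every non-trivial finite group $G$ is $(2,\lceil\sqrt{\log|G|}\,\rceil)$-small.

\begin{MainTheorem}\label{thm:containers}
Let $G$ be $(b,k)$-small. Then there is a set $\mathcal A$ of at most $|G|^{O(k)}$ abelian sections of $G$ with the following property. For each $H\le G$ there exist $A/B\in\mathcal A$ and a group $K$ such that $B\le K\le A$ and
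\[|H:H\cap K|\le b^{2k},\qquad|K:H\cap K|\le b^{2k}.\]
\end{MainTheorem}

The form of this statement is borrowed from the container method in combinatorics \cite{KW,BMS,ST}: a few elements of $H$ determine a section that almost contains $H$.

Aschbacher and Guralnick \cite{AG} showed that a soluble subgroup and one further element suffice to generate any finite group. Roney-Dougal and Tracey asked what other reductions of this kind are possible. They obtained one to nilpotent subgroups \cite[Theorem 7]{RDT}, in which the number of further elements depends on the socle length. The first half of the proof of Theorem~\ref{thm:containers} is a reduction all the way to abelian sections, and it has no such dependence.

\begin{MainTheorem}\label{thm:reduction}
Let $H$ be $(b,k)$-small. Then there are subgroups $Y\le N\le H$ such that $|H:N|\le b^{2k}$, the group $Y$ is generated by $O(k)$ elements, and $Y'=N'$. In particular, every finite group $H$ is generated by a nilpotent subgroup and $O(\sqrt{\log|H|})$ further elements.
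\end{MainTheorem}

We shall see that the square root in the first assertion cannot be improved.

Two questions remain open. Can $\sqrt{\log|G|}$ be replaced by a constant in Theorem~\ref{thm:main}? And for $d\ge3$ coprime to $p$, does the arithmetic group $\SL_d(\F_q[t])$ also satisfy the formula in Theorem~\ref{thm:growth}? Its growth is known to have type $n^{\log n}$ \cite{ANS}.

The paper is organised as follows. Section~\ref{sec:background} contains notation and background. In Section~\ref{sec:forms} we study spaces of alternating forms, and in Section~\ref{sec:reduction} we use them to prove Theorem~\ref{thm:reduction}. In Section~\ref{sec:centralisers} we show that an abelian subgroup is almost central in the centraliser of a few of its elements. These two results are combined in Section~\ref{sec:main} to give Theorems~\ref{thm:containers}, \ref{thm:main} and \ref{thm:BPS}. Theorems~\ref{thm:classical} and \ref{thm:growth} are proved in the last two sections.

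\section{Background: abelian groups, maximal subgroups and generation}\label{sec:background}

Until Section~\ref{sec:growth}, all groups are finite and all implied constants are absolute. We write $G'$ for the derived subgroup of $G$, and $d(G)$ for the least size of a generating set. We put $\gamma_3(G)=[G',G]$.

Sections of a $(b,k)$-small group are $(b,k)$-small. In such a group every proper subgroup has index at least $b$, so every chain of subgroups has length at most $k^2$.

The first sentence of the next lemma is standard (see \cite[Lemma 4.2]{Shalev} and \cite[Section 2]{RDT}). The second follows because $4(a+1)\le p^{3a}$ for $a\ge1$.

\begin{Lemma}\label{lem:count}
A group of order $p^a$ has at most $4p^{z(a-z)}$ subgroups of index $p^z$, for $0\le z\le a$, and has at least $p^{z(a-z)}$ if it is elementary abelian. Hence an abelian group $A$ of order $\prod_pp^{a_p}$ satisfies $|\Sub(A)|\le|A|^3\prod_pp^{a_p^2/4}$.
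\end{Lemma}

The classification of the finite simple groups enters the proofs of Theorems~\ref{thm:main}, \ref{thm:containers} and \ref{thm:reduction} only through the next result, which is elementary for soluble groups. Part (i) is due to Pyber (see \cite{Lub}), and sharper forms of both parts are proved in \cite{LPS}.

\begin{Theorem}[\cite{Lub,LPS}]\label{thm:LPS}
There is an integer $c_0$ such that every finite group $G$ has
\begin{enumerate}[\upshape(i)]
\item at most $n^{c_0}$ core-free maximal subgroups of index $n$, for each $n\ge2$; and
\item at most $|G|^{c_0}$ maximal subgroups.
\end{enumerate}
\end{Theorem}

\begin{Lemma}\label{lem:close}
Let $G$ be $(b,k)$-small, and let $K\le G$. Then at most $|G|^{O(k)}$ subgroups $H$ of $G$ satisfy both $|H:H\cap K|\le b^{2k}$ and $|K:H\cap K|\le b^{2k}$.
\end{Lemma}

\begin{proof}
We can reach $H\cap K$ from $K$ by passing to a maximal subgroup at most $2k$ times. So by Theorem~\ref{thm:LPS}(ii) there are $|G|^{O(k)}$ choices for $H\cap K$. The group $H$ is generated by $H\cap K$ and $2k$ further elements.
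\end{proof}

We also need a criterion for generation, which we prove by the method of \cite{Lub}. For a $Y$-module $W$, we write $\Hom_Y(C_Y(W),W)$ for the set of $Y$-equivariant homomorphisms from $C_Y(W)$ to $W$.

\begin{Lemma}\label{lem:generate}
Let $Y$ be $(b,k)$-small. Let $r$ be a positive integer such that $|\Hom_Y(C_Y(W),W)|\le|W|^r$ for every abelian chief factor $W$ of $Y$. Then $d(Y)\le r+O(\log 2k)$.
\end{Lemma}

\begin{proof}
Let $C$ be the core of a maximal subgroup of index $n$, so that $Y/C$ is primitive. If the socle $W$ of $Y/C$ is abelian, then $|W|=n$ and $W=C_Y(W)/C$, so $C$ is the kernel of an element of $\Hom_Y(C_Y(W),W)$. Otherwise, $C$ is the intersection of the centralisers in $Y$ of the one or two minimal normal subgroups of $Y/C$.

There are at most $k^2$ chief factors of $Y$ up to $Y$-isomorphism, so there are at most $k^2n^r+k^4\le2k^4n^r$ choices for $C$. By Theorem~\ref{thm:LPS}(i), the probability that $s$ independent uniform elements fail to generate $Y$ is at most $\sum_{n\ge2}2k^4n^{r+c_0-s}$. For $s\ge r+c_0+4\log k+3$ this is at most $\sum_{n\ge2}n^{-2}<1$.
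\end{proof}

\section{Spaces of alternating forms}\label{sec:forms}

Throughout this section, $V$ is a finite-dimensional vector space over $\F_p$, and $\Lambda$ is a linear space of alternating bilinear forms on $V$. For $U\le V$, let $\Lambda(U)$ be the space of forms in $\Lambda$ that vanish on $U\times U$. Recall that a form of rank $2j$ has exactly $\prod_{i=1}^j(p^i+1)$ maximal totally isotropic subspaces, each of codimension $j$.

Results like our first lemma go back to Flanders \cite{Flanders}; a version for quadratic forms over small fields is in \cite{HS}.

\begin{Lemma}\label{lem:flanders}
If every form in $\Lambda$ has rank at most $r$, then $\Lambda(U)=\Lambda$ for some subspace $U$ of codimension at most $2r$.
\end{Lemma}

\begin{proof}
We induct on $r$, and may assume that some $\alpha\in\Lambda$ has rank $r>0$. Let $R$ be the radical of $\alpha$, which has codimension $r$. It suffices to show that the restriction to $R$ of each $\beta\in\Lambda$ has rank at most $r/2$.

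Let $s$ be this rank. Choose an $s$-dimensional subspace $S$ of $R$ on which $\beta$ is non-degenerate, and let $W$ be its orthogonal complement in $V$ with respect to $\beta$. The forms $\beta$ and $\alpha+\beta$ agree on $S$, and $V=S\oplus W$ is an orthogonal decomposition for both. Also $\alpha|_W$ has rank $r$. Therefore
\[2r\ge\rk\beta+\rk(\alpha+\beta)=2s+\rk(\beta|_W)+\rk((\alpha+\beta)|_W)\ge2s+r.\qedhere\]
\end{proof}

\begin{Proposition}\label{prop:forms}
Let $k$ be a positive integer. Suppose that $\dim\Lambda\le k^2$, and that $\dim\Lambda(U)\le k\dim(V/U)$ for all $U\le V$. Then $\Lambda(U)=0$ for some subspace $U$ of dimension at most $12k$.
\end{Proposition}

\begin{proof}
We choose random vectors in two rounds. The first round removes the forms of large rank.

Fix a form $\beta$ of rank $2j$, with $j\ge k+1$. Choose $4k$ independent uniform vectors in turn, and work modulo the radical of $\beta$. Suppose that the vectors chosen so far span a totally isotropic space of dimension $i$, so that $i\le j$. The next vector is orthogonal to this space with probability $p^{-i}$, and lies in it with probability $p^{i-2j}\le p^{-k-1}$. So the probability that the final span is totally isotropic, and that it grows at precisely a given set of $a$ steps, is at most
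\[p^{-a(a-1)/2-(k+1)(4k-a)}\le p^{(k+1)(k+2)/2-4k(k+1)}\le p^{-k^2-4k}.\]
There are $2^{4k}$ sets of steps, so $\beta$ vanishes on the span with probability at most $p^{-k^2}$. Since $\Lambda$ has fewer than $p^{k^2}$ non-zero elements, there is a subspace $U_1$ of dimension at most $4k$ such that all forms in $\Lambda_1:=\Lambda(U_1)$ have rank at most $2k$.

By Lemma~\ref{lem:flanders}, the forms in $\Lambda_1$ vanish on a common subspace $V_1$ of codimension at most $4k$. A form of rank $2j$ in $\Lambda_1$ therefore vanishes on a subspace of codimension $j$ containing $V_1$. There are at most $p^{4kj}$ such subspaces, and by hypothesis at most $p^{kj}$ forms vanish on each. Hence $\Lambda_1$ contains at most $p^{5kj}$ forms of rank $2j$.

For $1\le j\le k$, each of these forms has at most $p^{j(j+1)}\le p^{2kj}$ maximal totally isotropic subspaces. So it vanishes on the span $U_2$ of $8k$ random vectors with probability at most $p^{2kj-8kj}$. As $\sum_{j=1}^kp^{-kj}<1$, we can choose $U_2$ with $\Lambda_1(U_2)=0$. Now take $U=U_1+U_2$.
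\end{proof}

\section{The proof of Theorem~\ref{thm:reduction}}\label{sec:reduction}

The idea of seeking a subgroup with few generators and the same derived subgroup comes from Sims's enumeration of $p$-groups \cite{Sims}. Such a subgroup need not exist in $H$ itself, as $C_p^m\wr C_p$ shows. We therefore first pass to a subgroup that optimises a weighted index, in the manner of Chermak and Delgado \cite{CD}.

\begin{Lemma}\label{lem:optimal}
Let $H$ be $(b,k)$-small. Then $H$ has a subgroup $N$ of index at most $b^{2k}$ such that
\begin{enumerate}[\upshape(i)]
\item $|N':K'|\le|N:K|^k$ for all $K\le N$; and
\item if a non-trivial irreducible $N$-module $V$ occurs $\delta$ times in a chief series of $N$, then $|\End_N(V)|^\delta\le|V|^k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $K\le H$, let $\nu(K)$ be the product of the orders of the non-central factors in a chief series of $K$. Choose $N\le H$ to minimise $|H:N|^k|N'|\nu(N)$. Comparison with $H$ gives $|H:N|^k\le|H|^2\le b^{2k^2}$. Comparison with $K\le N$ gives
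\begin{equation}\label{eq:optimal}
|N':K'|\,\frac{\nu(N)}{\nu(K)}\le|N:K|^k.
\end{equation}

By intersecting a chief series of $N$ with $K$, we see that $\nu(K)$ is at most the product of the orders of those factors of the series that $K$ does not centralise. In particular $\nu(K)\le\nu(N)$, and (i) follows.

For (ii), take $K=C_N(V)$, so that $\nu(N)/\nu(K)\ge|V|^\delta$. Let $e$ be the dimension of $V$ over the field $\End_N(V)$. Then $|N:K|\le|V|^e$, so \eqref{eq:optimal} gives $\delta\le ek$, which is (ii).
\end{proof}

Next we show that a few elements, together with $N'$, control the action of $N$ on its abelian chief factors.

\begin{Lemma}\label{lem:clifford}
Let $N$ be $(b,k)$-small. Let $\mathcal V$ consist of the abelian factors in a chief series of $N$, and the trivial modules $\F_p$ for the primes $p$ dividing $|N|$. Then there is a set $X\subseteq N$ of size $O((\log2k)^2)$ such that
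\[\Hom_Y(V,W)=\Hom_N(V,W)\]
whenever $V,W\in\mathcal V$ and $\langle X\rangle N'\le Y\le N$.
\end{Lemma}

\begin{proof}
Let $V\in\mathcal V$, and let $Y_1\le Y_2$ be normal subgroups of $N$. Put $E_i=\End_{Y_i}(V)$, so that $E_2\subseteq E_1$. We claim that if $E_1\ne E_2$ then $\dim E_1\ge2\dim E_2$, where dimensions are over the prime field.

By Clifford's theorem, $E_2\cong\mathrm M_a(F)^s$ for some finite field $F$, and $N$ transitively permutes the primitive central idempotents $\epsilon_1,\ldots,\epsilon_s$ of $E_2$. The quotient $M=E_1/E_2$ is a non-zero $E_2$-bimodule on which $N$ acts compatibly. So for each $i$ there is a $j$ with $\epsilon_iM\epsilon_j\ne0$. The matrix units on the left and right split $\epsilon_iM\epsilon_j$ into $a^2$ isomorphic non-zero $F$-spaces. Hence $|M|\ge|F|^{a^2s}=|E_2|$, as claimed.

We build $X$ in rounds, starting from the empty set, and write $Y=\langle X\rangle N'\unlhd N$. Call a pair $(V,W)$ \emph{bad} if $\Hom_Y(V,W)\ne\Hom_N(V,W)$. For a bad pair, the elements of $N$ that act trivially on $\Hom_Y(V,W)$ form a proper subgroup, which a random element avoids with probability at least $1/2$. There are at most $4k^4$ pairs. So by adding $O(\log2k)$ elements to $X$, we can make $\Hom_Y(V,W)$ strictly smaller for all bad pairs at once. This is one round.

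Each $\End_Y(V)$ has dimension at most $k^4$. By the claim, after at most $4\log k$ rounds no pair $(V,V)$ is bad. Each $V\in\mathcal V$ is then irreducible for $Y$, since it is completely reducible and $\End_Y(V)$ is a field. So $\Hom_Y(V,W)$ has dimension at most one over $\End_N(V)$, and one more round removes all bad pairs. Enlarging $Y$ creates no new ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $N$ be as in Lemma~\ref{lem:optimal}. For each prime $p$ dividing $|N|$, put
\[V_p=N/N'N^p,\qquad W_p=N'/\gamma_3(N)(N')^p.\]
Commutation induces an alternating bilinear map $V_p\times V_p\to W_p$ whose values span $W_p$. This identifies the dual of $W_p$ with a space $\Lambda$ of alternating forms on $V_p$, and $\dim\Lambda\le k^2$. If $K$ is the preimage in $N$ of a subspace $U$ of $V_p$, then $\Lambda(U)$ is the annihilator of the image of $K'$ in $W_p$. Hence
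\[|\Lambda(U)|\le|N':K'|\le|N:K|^k=|V_p:U|^k.\]
By Proposition~\ref{prop:forms}, there are $12k$ vectors in $V_p$ whose commutators span $W_p$. Since $N$ maps onto $\prod_pV_p$, we can lift these vectors for all $p$ simultaneously. This gives a set $X_0\subseteq N$ of size at most $12k$ such that
\begin{equation}\label{eq:X0}
\langle X_0\rangle'\gamma_3(N)=N'.
\end{equation}

Let $X$ be as in Lemma~\ref{lem:clifford}, and put $Y=\langle X_0,X\rangle N'\unlhd N$. We first show that $Y'=N'$. The group $N/Y'$ is metabelian, and $Y$ centralises each of its chief factors $V$. Since $\Hom_Y(\F_p,V)=\Hom_N(\F_p,V)$, these factors are central, so $N/Y'$ is nilpotent. By \eqref{eq:X0}, the second and third terms of its lower central series coincide. Hence $N/Y'$ is abelian, as required. It follows that $d(Y/Y')\le r:=12k+|X|=O(k)$.

Next we check the hypothesis of Lemma~\ref{lem:generate}. Let $W$ be an abelian chief factor of $Y$. If $W$ is central then $|\Hom(Y,W)|\le|W|^r$, so suppose that it is not. Take a chief series of $N$ through $Y$. By Lemma~\ref{lem:clifford}, on restriction to $Y$ its abelian factors remain irreducible and keep their endomorphism fields, and non-isomorphic factors remain non-isomorphic. So $W$ is the restriction of a non-central chief factor $V$ of $N$, and its multiplicity $\delta$ as a chief factor of $Y$ is at most that of $V$ in $N$. By Lemma~\ref{lem:optimal}(ii),
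\[|\Hom_Y(C_Y(W),W)|\le|\End_Y(W)|^\delta=|\End_N(V)|^\delta\le|W|^k\le|W|^r.\]
Lemma~\ref{lem:generate} now gives $d(Y)=O(k)$.

For the last assertion, let $F\le N$ be minimal subject to $FN'=N$. Then $F\cap N'$ lies in the Frattini subgroup of $F$, so $F$ is nilpotent. The group $H$ is generated by $F$, $Y$ and $2k$ further elements.
\end{proof}

To see that the square root is needed, let $p$ be odd, and let $H$ be the free group of class two and exponent $p$ on $d$ generators, so that $\log_p|H|=d(d+1)/2$. If $|H:N|=p^j$ with $j\le d-2$, then $\log_p|N'|\ge\binom{d-j}2$. Any $Y\le H$ with $Y'=N'$ therefore needs at least $d-j$ generators.

\section{Centralisers of abelian subgroups}\label{sec:centralisers}

A group of order $p^\ell$ can have $p^{\Omega(\ell^2)}$ maximal abelian subgroups, as extraspecial groups show. So we cannot hope to place all of the abelian subgroups inside a few abelian subgroups. The result of this section will allow us to place them in a few abelian sections instead.

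It is a relative of B.~H.~Neumann's theorem on groups with bounded conjugacy classes \cite{Neumann}. The argument below that $SS^{-1}$ is a subgroup is Freiman's \cite{Freiman}.

\begin{Proposition}\label{prop:central}
Let $\Gamma$ be $(b,k)$-small, and let $N$ be an abelian subgroup of $\Gamma$. Then there exist $X\subseteq N$ with $|X|\le15k$, and $x\in N$, such that $C=C_\Gamma(X)$ and $D=[x,C]$ satisfy
\[N\le C,\qquad D\unlhd C,\qquad[N,C]\le D,\qquad|D|\le b^{k+1}.\]
\end{Proposition}

\begin{proof}
For $X\subseteq N$, let $m(X)$ be the largest size of a $C_\Gamma(X)$-conjugacy class of an element of $N$. This does not increase when $X$ grows.

Start with $X=\emptyset$. As long as $m(X)>b^k$, add to $X$ an element whose class has size $m(X)$. Each step divides $|C_\Gamma(X)|$ by more than $b^k$, so there are at most $k$ steps. Next, as long as there are $x,z\in N$ with $m(X\cup\{x,z\})\le\frac9{10}m(X)$, add them to $X$. If $b=2$ there are at most $7k$ such steps, since $(9/10)^7<1/2$. Otherwise $m(X)$ is a power of $b$, and there are at most $k$.

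We finish with $|X|\le15k$. Put $C=C_\Gamma(X)\ge N$ and $m=m(X)\le b^k$. Then
\begin{equation}\label{eq:stable}
\text{for all }x,z\in N\text{ there is }y\in N\text{ with }|y^{C_C(x,z)}|>\tfrac9{10}m.
\end{equation}
Fix $x\in N$ whose class $S=x^C$ has size $m$. Call $y\in N$ \emph{good} if $|y^{C_C(x)}|>\frac9{10}m$. Good elements exist, by \eqref{eq:stable}.

Let $y$ be good, and put $T=y^C$ and $U=(xy)^C$. Both sets have size at most $m$. Now $xT\cap U$ contains $xy^{C_C(x)}$, so by conjugation $|sT\cap U|>\frac9{10}m$ for all $s\in S$. Any two of the sets $sT$ therefore share more than $\frac45m$ elements; that is,
\begin{equation}\label{eq:overlap}
|gT\cap T|>\tfrac45m\quad\text{for all }g\in S^{-1}S.
\end{equation}
Since $\sum_{g\in C}|gT\cap T|=|T|^2\le m^2$, it follows that $|S^{-1}S|<\frac54m$.

Let $D=SS^{-1}$. For $s_1,s_2\in S$, the subsets $S^{-1}s_1$ and $S^{-1}s_2$ of $S^{-1}S$ share more than $\frac34m$ elements. Equivalently, $|gS\cap S|>\frac34m$ for all $g\in D$. So if $g,h\in D$ then $g^{-1}S$ meets $hS$, and hence $gh\in D$. Thus $D$ is a subgroup, and summing $|gS\cap S|$ over $D$ gives $|D|<\frac43m\le b^{k+1}$. As $S$ is the class of $x$, we have $D=[x,C]\unlhd C$ and $S\subseteq Dx$. In particular, $S^{-1}S\subseteq D$.

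It remains to show that $N$ is central modulo $D$. Observe that a conjugacy class of $C$ is divided equally among the cosets of $D$ that it meets. If $y$ is good and $T=y^C$ meets $r$ cosets, then by \eqref{eq:overlap}
\[\frac{m^2}r\ge\frac{|T|^2}r=\sum_{g\in D}|gT\cap T|>\tfrac45m^2.\]
So $r=1$, and every good element is central modulo $D$.

Finally, let $z\in N$, and choose $y$ as in \eqref{eq:stable}. Then $y$ is good. The class $(zy)^C$ has size at most $m$, and it contains the set $zy^{C_C(x,z)}$, which lies in $Dzy$ and has size greater than $m/2$. So this class meets only one coset of $D$. Hence $zy$ is central modulo $D$, and so is $z$.
\end{proof}

\section{The proofs of Theorems~\ref{thm:main}, \ref{thm:BPS} and \ref{thm:containers}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:containers}]
Let $H\le G$, and let $Y\le N\le H$ be as in Theorem~\ref{thm:reduction}. Apply Proposition~\ref{prop:central} to the abelian subgroup $N/Y'$ of $\Gamma=N_G(Y')/Y'$, to obtain $X$, $x$, $C$ and $D$. Let $B$ and $A$ be the preimages in $N_G(Y')$ of $D$ and of the centre of $C/D$, respectively. Then $A/B$ is an abelian section of $G$, with $N\le A$ and $|B:Y'|\le b^{k+1}$.

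Put $K=NB$. Then $B\le K\le A$ and $N\le H\cap K$. Moreover $|H:N|\le b^{2k}$ and $|K:N|\le|B:Y'|\le b^{2k}$.

The pair $(A,B)$ is determined by generators of $Y$ and by preimages in $G$ of $x$ and of the elements of $X$. This is a list of $O(k)$ elements of $G$. So at most $|G|^{O(k)}$ sections arise as $H$ varies, and we let $\mathcal A$ be the set of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $G\ne1$. Take $b=2$, or $b=p$ for the last assertion, and let $k=\lceil\sqrt{\log_b|G|}\,\rceil\le2\sqrt{\log_b|G|}$. In Theorem~\ref{thm:containers} there are $|G|^{O(k)}$ choices for $A/B$, and then at most $\sa(G)$ choices for $K$. By Lemma~\ref{lem:close}, each $K$ arises from at most $|G|^{O(k)}$ subgroups $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BPS}]
If an abelian section has order $\prod_pp^{a_p}$, then $\sum_pa_p^2\log p\le a^2$. So Lemma~\ref{lem:count} gives $\sa(G)\le2^{a^2/4+3a}$. Sabatini \cite{Sabatini} proved that for some absolute constant $\delta>0$, every sufficiently large finite group $G$ has an abelian section of order at least $|G|^{\delta/\log\log|G|}$. Hence $\log|G|=O(a\log a)$, and the result follows from Theorem~\ref{thm:main}.
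\end{proof}

As an illustration, we now derive the bound \eqref{eq:RDT} of Roney-Dougal and Tracey. Taking a minimal supplement shows that each abelian section of $\Sn_n$ is a quotient of a nilpotent subgroup $F$. Let $n_p$ be the sum of the non-trivial $p$-parts of the orbit lengths of $F$. Then $\sum_pn_p\le n$, and the Sylow $p$-subgroup of $F$ embeds in $\Sn_{n_p}$. By \cite{KP}, its abelianisation has order at most $p^{n_p/p}$. So Lemma~\ref{lem:count} gives
\[\log\sa(\Sn_n)\le\sum_p\frac{n_p^2\log p}{4p^2}+O(n)\le\frac{n^2}{16}+O(n).\]
With Theorem~\ref{thm:main}, this already proves Pyber's conjecture.

For the error term, recall that $\Sn_n$ has $2^{O(n\log n)}$ maximal soluble subgroups \cite{Pyber}, each of order at most $24^{n/3}$ \cite{Dixon}. Applying Theorem~\ref{thm:main} to each of them bounds the number of soluble subgroups by $2^{n^2/16+O(n^{3/2})}$. By \cite{AG}, the number of all subgroups is at most $n!$ times this.

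\section{The proof of Theorem~\ref{thm:classical}}\label{sec:classical}

In this section $q=p^f$, and $L$ is one of $\GL_n(q)$, $\SL_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$ and $\Omega_n^\epsilon(q)$. Let $U$ be a Sylow $p$-subgroup of $L$. Put $Q=q^2$ in the unitary case, and $Q=q$ otherwise. In the cases other than $\GL_n(q)$ and $\SL_n(q)$, let $m$ be the Witt index, so that $|L|=Q^{2m^2}q^{O(n)}$.

In view of Theorem~\ref{thm:main}, our task is to bound the abelian sections of $U$. For the corresponding bound on numbers of generators in $\GL_n(p)$, see \cite{Patterson}.

\begin{Lemma}\label{lem:unipotent}
Let $P\le U$. Then $|P:P'|\le q^{\lfloor n^2/4\rfloor}$ in the linear cases, and $|P:P'|\le Q^{m^2/2}q^{O(n)}$ in the others.
\end{Lemma}

\begin{proof}
Let $\Phi$ be the relative root system of $L$, so that $U$ is generated by the root subgroups $U_\alpha$ with $\alpha\in\Phi^+$. Let $\Psi=\Phi$ in the linear cases, and otherwise let $\Psi=\{\pm e_i\pm e_j:1\le i<j\le m\}$. For $\alpha\in\Psi$, the group $U_\alpha$ is the additive group of $\F_Q$. If $\alpha,\beta,\alpha+\beta\in\Psi$, then commutation $U_\alpha\times U_\beta\to U_{\alpha+\beta}$ is multiplication in $\F_Q$, up to signs and field automorphisms. The roots outside $\Psi$, if there are any, contribute a factor $q^{O(n)}$ to $|U|$.

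Choose a linear functional $\omega$ that is positive and injective on $\Phi^+$. Let $U(r)$ be generated by the $U_\alpha$ with $\omega(\alpha)\ge r>0$. The commutator relations give $[U(r),U(s)]\le U(r+s)$, and for $\alpha\in\Psi^+$ the factor of this filtration at $\omega(\alpha)$ is $U_\alpha$. Let $p^{s_\alpha}$ and $p^{s'_\alpha}$ be the orders of the subgroups that $P$ and $P'$ induce on this factor. Then
\begin{equation}\label{eq:roots}
\log_p|P:P'|\le\sum_{\alpha\in\Psi^+}(s_\alpha-s'_\alpha)+O(fn),
\end{equation}
with no error term in the linear cases. Moreover, if $\alpha,\beta,\alpha+\beta\in\Psi^+$ and $s_\beta>0$, then $s'_{\alpha+\beta}\ge s_\alpha$.

For each integer $\theta$ with $1\le\theta\le\log_pQ$, let $E_\theta=\{\alpha\in\Psi^+:s'_\alpha<\theta\le s_\alpha\}$. The sum in \eqref{eq:roots} equals $\sum_\theta|E_\theta|$. By the last sentence of the previous paragraph, $E_\theta$ contains no triple $\alpha,\beta,\alpha+\beta$.

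In the linear cases, the positive roots are the edges of the complete graph on $n$ vertices, and its triangles are the triples $\alpha,\beta,\alpha+\beta$. So $|E_\theta|\le\lfloor n^2/4\rfloor$, by Mantel's theorem on triangle-free graphs.

In the other cases, each $\sigma\in\{\pm1\}^m$ gives a subsystem $\{\sigma_ie_i-\sigma_je_j:i\ne j\}$ of type $A_{m-1}$. By the same argument, it contains at most $m^2/4$ elements of $E_\theta$. Each root in $\Psi$ lies in this subsystem for half of the choices of $\sigma$, so $|E_\theta|\le m^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Let $H\le L$. Then $H/O_p(H)$ acts faithfully on the direct sum of the composition factors of the natural module. Kov\'acs and Robinson \cite{KR} proved that a finite completely reducible linear group of dimension $n$ is generated by at most $3n/2$ elements. Since $O_p(H)$ is conjugate to a subgroup of $U$, we deduce that $|\Sub(L)|\le|L|^{3n/2+1}|\Sub(U)|$.

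Let $p^a$ be the largest order of an abelian section of $U$. As $|L|\le p^{fn^2}$, the $p$-group case of Theorem~\ref{thm:main} and Lemma~\ref{lem:count} give
\[\log_p|\Sub(L)|\le a^2/4+O(f^{3/2}n^3).\]
Each simple classical group $G$ is a central quotient of a group $L$, and Lemma~\ref{lem:unipotent} shows that $a\le(1/4+O(1/n))\log_p|G|$. In the linear cases it gives $a\le f\lfloor n^2/4\rfloor$. Both upper bounds follow.

In the linear cases, the unipotent radical of the stabiliser of an $\lfloor n/2\rfloor$-space is elementary abelian of order $q^{\lfloor n^2/4\rfloor}$. In the others, the groups $U_{e_i+e_j}$ with $i<j$ generate an elementary abelian group of order $Q^{m(m-1)/2}$. These subgroups embed in $G$, so Lemma~\ref{lem:count} gives both lower bounds.
\end{proof}

\section{The proof of Theorem~\ref{thm:growth}}\label{sec:growth}

Fix $q$, $d$ and $\Gamma$ as in Theorem~\ref{thm:growth}; implied constants may now depend on them. Let $S=\SL_d(\F_q[[t]])$, and let $S_i$ be the kernel of reduction modulo $t^i$. Put $\mathfrak g=\mathfrak{sl}_d(\F_q)$ and $e=\log_p|\mathfrak g|$. Since $p\nmid d$, we have $[\mathfrak g,\mathfrak g]=\mathfrak g$. All subgroups, including derived subgroups, are taken to be closed.

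We use graded Lie rings, as in \cite{LS,BG,ANS}. For $i\ge1$ we identify $S_i/S_{i+1}$ with $\mathfrak g$, so that commutation induces the Lie bracket. For $H\le S_1$, let $L_i(H)$ be the image of $H\cap S_i$ in $\mathfrak g$. Then
\[|S_1:H|=\prod_{i\ge1}|\mathfrak g:L_i(H)|\quad\text{and}\quad[L_i(H),L_j(H)]\subseteq L_{i+j}(H').\]

\begin{Lemma}\label{lem:level}
Let $\kappa$ be a non-negative integer. If $H\le S_1$ has index at most $p^\kappa$, then $H\ge S_{2\kappa+2}$.
\end{Lemma}

\begin{proof}
At most $\kappa$ of the groups $L_j(H)$ are proper. So for each $i\ge2\kappa+2$ there is a $j$ with $L_j(H)=L_{i-j}(H)=\mathfrak g$, and hence $L_i(H)=\mathfrak g$.
\end{proof}

The next bound is attained by every $S_i$. For $d=2$ it corresponds to the bound on numbers of generators in \cite{BG}.

\begin{Proposition}\label{prop:loop}
Every open subgroup $H$ of $S_1$ satisfies $|H:H'|\le p^e|S_1:H|$.
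\end{Proposition}

\begin{proof}
Let $\mathfrak t$ be the space of diagonal matrices in $\mathfrak g$, and let $E_{uv}$ denote a matrix unit. Choose real numbers $\omega_1,\ldots,\omega_d$ whose differences $\omega_u-\omega_v$, for $u\ne v$, are distinct. Grade $\mathfrak g$ by giving $\mathfrak t$ weight $0$ and $E_{uv}$ weight $\omega_u-\omega_v$. The \emph{leading term} of a non-zero matrix is its non-zero component of least weight. If the bracket of two leading terms is non-zero, then it is the leading term of the bracket.

The leading terms of the elements of $L_i(H)$, together with zero, form additive groups $M_0(i)\le\mathfrak t$ and $M_{uv}(i)\le\F_qE_{uv}$ for $u\ne v$. The product of their orders is $|L_i(H)|$. Let all of these groups be zero for $i=0$, and put
\[x_{uv}=\sum_{i\ge0}\log_q|\F_qE_{uv}:M_{uv}(i)|,\qquad x_0=\sum_{i\ge0}\log_q|\mathfrak t:M_0(i)|,\qquad x=x_0+\sum_{u\ne v}x_{uv}.\]
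Then $q^x=p^e|S_1:H|$. Define $x'_{uv}$, $x'_0$ and $x'$ in the same way for $H'$. We must show that $x'\le2x$.

Let $j_{uv}$ be the least $i$ with $M_{uv}(i)\ne0$, so that $j_{uv}\le x_{uv}$. Let $h_{uv}$ be the least $i$ such that $M_0(i)$ contains a matrix whose $u$th and $v$th diagonal entries differ. Bracketing with this matrix embeds $M_{uv}(i)$ in the corresponding group for $H'$ at level $i+h_{uv}$. Therefore
\begin{equation}\label{eq:a}
x'_{uv}\le x_{uv}+h_{uv}.
\end{equation}
In the same way, for distinct $u,v,w$, bracketing with a non-zero element of $M_{wv}(j_{wv})$ gives
\begin{equation}\label{eq:b}
x'_{uv}\le x_{uw}+x_{wv}.
\end{equation}

Now order $\{1,\ldots,d\}$ arbitrarily, and let $\Delta$ be the set of the $d-1$ consecutive pairs $(u,v)$. The matrices $[E_{uv},E_{vu}]=E_{uu}-E_{vv}$, for $(u,v)\in\Delta$, form a basis of $\mathfrak t$. So bracketing each $M_{uv}(i)$ with a non-zero element of $M_{vu}(j_{vu})$ gives the first inequality in
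\begin{equation}\label{eq:c}
x'_0\le\sum_{(u,v)\in\Delta}(x_{uv}+x_{vu}),\qquad x_0\ge\sum_{(u,v)\in\Delta}h_{uv}.
\end{equation}
For the second, note that since $p\nmid d$, the differences between the $u$th and $v$th entries, for $(u,v)\in\Delta$, are coordinates on $\mathfrak t$. The coordinate for $(u,v)$ vanishes on $M_0(i)$ whenever $i<h_{uv}$.

Let $\bar x$ and $\bar h$ be the means of $x_{uv}$ and $h_{uv}$ over all $u\ne v$. Averaging \eqref{eq:c} over all orderings gives
\[x'_0\le2(d-1)\bar x\quad\text{and}\quad x\ge(d-1)(d\bar x+\bar h).\]
By \eqref{eq:a} we have $x'\le d(d-1)(\bar x+\bar h)+2(d-1)\bar x$, and so
\[2x-x'\ge(d-1)(d-2)(\bar x-\bar h).\]
This completes the proof unless $d\ge3$ and $\bar h>\bar x$. In that case, averaging \eqref{eq:b} gives $x'\le2d(d-1)\bar x+2(d-1)\bar x\le2x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $\kappa=\lfloor\log_pn\rfloor$, which we may assume to be large.

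For the lower bound, put $i=\lfloor3\kappa/(4e)\rfloor$ and $z=\lfloor\kappa/4\rfloor$. Then $S_i\le\Gamma$ and $|S:S_i|\le p^{ei}$, and $S_i/S_{2i}$ is elementary abelian of order $p^{ei}$. Its subgroups of index $p^z$ give subgroups of index at most $n$ in $\Gamma$. By Lemma~\ref{lem:count}, there are at least $p^{z(ei-z)}=p^{\kappa^2/8-O(\kappa)}$ of them.

For the upper bound, consider first the subgroups $H$ of index at most $n$ in $S_1$. By Lemma~\ref{lem:level} we may count them in $G=S_1/S_{2\kappa+2}$, which is $(p,k)$-small for some $k=O(\sqrt\kappa)$. Let $A/B\in\mathcal A$ and $K$ be given by Theorem~\ref{thm:containers}, and write $|G:A|=p^u$ and $|A:K|=p^z$. Then $u+z\le\kappa+2k$. Proposition~\ref{prop:loop}, applied to the preimage of $A$, gives $|A/B|\le p^{u+e}$. So by Lemma~\ref{lem:count}, for fixed $A/B$ and $z$ the number of choices for $K$ is at most
\[4p^{z(u+e-z)}\le4p^{z(\kappa+2k+e-2z)}\le4p^{(\kappa+2k+e)^2/8}=p^{\kappa^2/8+O(\kappa^{3/2})}.\]
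By Theorem~\ref{thm:containers} and Lemma~\ref{lem:close}, the choices of $A/B$, of $z$, and of $H$ given $K$ contribute a factor $|G|^{O(k)}=p^{O(\kappa^{3/2})}$. This proves the upper bound for $S_1$.

A subgroup $H$ of index at most $n$ in $S$ is generated by $H\cap S_1$ and $O(1)$ further elements, which matter only modulo $S_{2\kappa+2}$. Hence $s_n(S)\le p^{O(\kappa)}s_n(S_1)$. Since $s_n(\Gamma)\le s_{n|S:\Gamma|}(S)$, the upper bound holds for $\Gamma$.

Finally, take $\Gamma=S_1$, with $d=2$ if $p$ is odd and $d=3$ if $p=2$. This is a pro-$p$ group whose subgroup growth is not polynomial, yet $s_n(\Gamma)\le n^{c\log_pn}$ for every $c>1/8$ and all large $n$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ANS} M.~Ab\'ert, N.~Nikolov and B.~Szegedy, Congruence subgroup growth of arithmetic groups in positive characteristic, \emph{Duke Math. J.} 117 (2003), 367--383.
\bibitem{AG} M.~Aschbacher and R.~Guralnick, Solvable generation of groups and Sylow subgroups of the lower central series, \emph{J. Algebra} 77 (1982), 189--201.
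\bibitem{BMS} J.~Balogh, R.~Morris and W.~Samotij, Independent sets in hypergraphs, \emph{J. Amer. Math. Soc.} 28 (2015), 669--709.
\bibitem{BG} Y.~Barnea and R.~Guralnick, Subgroup growth in some pro-$p$ groups, \emph{Proc. Amer. Math. Soc.} 130 (2002), 653--659.
\bibitem{BPS} A.~V.~Borovik, L.~Pyber and A.~Shalev, Maximal subgroups in finite and profinite groups, \emph{Trans. Amer. Math. Soc.} 348 (1996), 3745--3761.
\bibitem{CD} A.~Chermak and A.~Delgado, A measuring argument for finite groups, \emph{Proc. Amer. Math. Soc.} 107 (1989), 907--914.
\bibitem{Dixon} J.~D.~Dixon, The Fitting subgroup of a linear solvable group, \emph{J. Austral. Math. Soc.} 7 (1967), 417--424.
\bibitem{Flanders} H.~Flanders, On spaces of linear transformations with bounded rank, \emph{J. London Math. Soc.} 37 (1962), 10--16.
\bibitem{Freiman} G.~A.~Freiman, Groups and the inverse problems of additive number theory (Russian), in \emph{Number-theoretic studies in the Markov spectrum and in the structural theory of set addition}, Kalinin, 1973, 175--183.
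\bibitem{FS} M.~Fusari and P.~Spiga, On the maximum number of subgroups of a finite group, arXiv:2304.14200.
\bibitem{GLP} D.~Goldfeld, A.~Lubotzky and L.~Pyber, Counting congruence subgroups, \emph{Acta Math.} 193 (2004), 73--104.
\bibitem{HS} E.~Haramaty and A.~Shpilka, On the structure of cubic and quartic polynomials, \emph{Proc. 42nd ACM Symposium on Theory of Computing} (2010), 331--340.
\bibitem{KW} D.~J.~Kleitman and K.~J.~Winston, On the number of graphs without 4-cycles, \emph{Discrete Math.} 41 (1982), 167--172.
\bibitem{KP} L.~G.~Kov\'acs and C.~E.~Praeger, Finite permutation groups with large abelian quotients, \emph{Pacific J. Math.} 136 (1989), 283--292.
\bibitem{KR} L.~G.~Kov\'acs and G.~R.~Robinson, Generating finite completely reducible linear groups, \emph{Proc. Amer. Math. Soc.} 112 (1991), 357--364.
\bibitem{LPS} M.~W.~Liebeck, L.~Pyber and A.~Shalev, On a conjecture of G.~E.~Wall, \emph{J. Algebra} 317 (2007), 184--197.
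\bibitem{Lub} A.~Lubotzky, The expected number of random elements to generate a finite group, \emph{J. Algebra} 257 (2002), 452--459.
\bibitem{LN} A.~Lubotzky and N.~Nikolov, Subgroup growth of lattices in semisimple Lie groups, \emph{Acta Math.} 193 (2004), 105--139.
\bibitem{LS} A.~Lubotzky and A.~Shalev, On some $\Lambda$-analytic pro-$p$ groups, \emph{Israel J. Math.} 85 (1994), 307--337.
\bibitem{Mann} A.~Mann, Subgroup growth in pro-$p$ groups, in \emph{New horizons in pro-$p$ groups}, Birkh\"auser, 2000, 233--247.
\bibitem{Neumann} B.~H.~Neumann, Groups covered by permutable subsets, \emph{J. London Math. Soc.} 29 (1954), 236--248.
\bibitem{Patterson} A.~R.~Patterson, The minimal number of generators for $p$-subgroups of $\GL(n,p)$, \emph{J. Algebra} 32 (1974), 132--140.
\bibitem{Pyber} L.~Pyber, Enumerating finite groups of given order, \emph{Ann. of Math.} 137 (1993), 203--220.
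\bibitem{RDT} C.~M.~Roney-Dougal and G.~Tracey, Subgroups of symmetric groups: enumeration and asymptotic properties, arXiv:2503.05416.
\bibitem{Sabatini} L.~Sabatini, The growth of abelian sections, \emph{Ann. Mat. Pura Appl.} 202 (2023), 1197--1216.
\bibitem{ST} D.~Saxton and A.~Thomason, Hypergraph containers, \emph{Invent. Math.} 201 (2015), 925--992.
\bibitem{Shalev} A.~Shalev, Growth functions, $p$-adic analytic groups, and groups of finite coclass, \emph{J. London Math. Soc.} 46 (1992), 111--122.
\bibitem{Sims} C.~C.~Sims, Enumerating $p$-groups, \emph{Proc. London Math. Soc.} 15 (1965), 151--166.
\end{thebibliography}

\end{document}
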